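# Noetherian Hochschild cohomology, ellipticity and stratification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shamir constructed a spectral sequence for the Hochschild cohomology of a coconnective dga and deduced that $HH^*(C^*(X;\mathbb F_p))$ is Noetherian when $X$ is $p$-finite and $p$-elliptic. We prove the converse, at every prime. We show that the ring is then F-isomorphic to a polynomial ring and that it stratifies the derived category of $C_*(\Omega X;\mathbb F_p)$. We also prove that a commutative algebra of finite type over a field has Noetherian Hochschild cohomology only if it is locally a complete intersection.

## 1. Introduction

Fix a prime $p$ and put $k=\mathbb F_p$. Let $X$ be a simply connected CW complex of finite type with $H_*(X;k)$ finite-dimensional. Write
$$R=C_*(\Omega X;k),\qquad H=H_*(\Omega X;k),\qquad S=HH^*(C^*(X;k)),\qquad \mathsf D=\mathsf D(R).$$
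The space $X$ is *$p$-elliptic* if $\dim H_n$ grows at most polynomially. Let $\chi:S\to H$ be the shearing map.

### Previous results

Shamir [S1, Theorem 1.3] constructed a multiplicative spectral sequence $H^*(X;k)\otimes H\Rightarrow S$ with edge map $\chi$. Using the structure theorem of Félix, Halperin and Thomas [FHT], he obtained its main consequence: if $X$ is $p$-elliptic, then $S$ is Noetherian and $H$ is a finite $S$-module. He left two problems open.

1. Determine when $S$ *stratifies* $\mathsf D$ in the sense of Benson, Iyengar and Krause [BIK2]. He calls this his ultimate goal.
2. Decide whether Noetherian Hochschild cohomology characterizes complete intersections among finite-dimensional commutative local algebras.

The best related results I know are the following.

- Benson, Greenlees and Shamir [BGS] used the finiteness theorem to compare complete intersection conditions on spaces. Jones and McCleary [JM] proved that the loop homology of a $p$-elliptic manifold is finite over a polynomial subalgebra. Briggs and Gélinas [BG] identified the image of $\chi$ as an $A_\infty$-centre.
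- Shamir [S2] proved stratification under two further hypotheses: $H$ is commutative, regular and concentrated in even degrees, and $\chi$ is surjective.
- Towards a converse, there are growth estimates for free loop space homology in special cases. These include spaces with a commutative cochain model [HV] and, rationally, moment-angle manifolds [BBCG].
- For commutative algebras, Avramov and Iyengar [AI] proved that sufficiently long gaps in Hochschild cohomology force smoothness.

### New results

**Theorem A.** *The following are equivalent.*

- (a) *$X$ is $p$-elliptic.*
- (b) *$S$ is Noetherian.*
- (c) *$S$ is finite over a polynomial subalgebra $P=k[z_1,\dots,z_c]$, and there is a power $q$ of $p$ such that $s^q\in P$ for every homogeneous $s\in S$.*
- (d) *$S$ is Noetherian and stratifies $\mathsf D$.*
- (e) *Some graded-commutative Noetherian ring stratifies $\mathsf D$.*

*In this case $P$ can be chosen so that $\chi$ maps it isomorphically onto a central Hopf subalgebra of $H$, over which $H$ is finite and free.*

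The implication (a)⇒(b) is Shamir's. What is new is the converse, the stronger conclusions (c) and (d), and the implication (e)⇒(a). Condition (c) determines both the abutment and the edge of Shamir's spectral sequence up to F-isomorphism. The equivalence of (a), (d) and (e) solves the first problem.

**Corollary B.**

1. *The mod $p$ Chas–Sullivan ring of a closed simply connected manifold is finitely generated if and only if the manifold is $p$-elliptic.*
2. *Let $X$ be $p$-elliptic, and let $\operatorname{Spec}P$ be the set of homogeneous primes of $P$. Localizing subcategories of $\mathsf D$ correspond bijectively to subsets of $\operatorname{Spec}P$. Thick subcategories of compact objects correspond bijectively to specialization-closed subsets. The telescope conjecture holds for $\mathsf D$.*

The next theorem solves the second problem, in every characteristic and every Krull dimension.

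**Theorem C.** *Let $A$ be a commutative algebra of finite type over any field. Then $HH^*(A)$ is Noetherian if and only if $A$ is locally a complete intersection.*

The new direction is "only if". Neither converse is formal: for noncommutative algebras, Hochschild cohomology can be finite-dimensional while the Ext algebra of the ground field is infinite-dimensional [BGMS].

## 2. Conventions and quoted results

In Sections 2–6 gradings are homological. "Central" means graded central, "finite" means finitely generated as a module, and signs $\pm$ follow the Koszul rule. We write $(-)^\vee$ for the graded dual, $(-)^+$ for an augmentation ideal, and $[M,N]_n=\operatorname{Hom}(\Sigma^nM,N)$.

The algebra $H$ is a connected cocommutative Hopf algebra of finite type. Its coproduct is written $\Delta h=\sum h'\otimes h''$, its counit $\varepsilon$, and its antipode $\sigma$. Put
$$d=\max\{i:H_i(X;k)\ne0\},\qquad \ell=\dim_kH_*(X;k).$$

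**2.1. The shearing map.** There is a ring isomorphism $S\cong HH^*(R)$ under which $\chi$ becomes the canonical map $HH^*(R)\to H$; see [FMT], [BG] and [S1, §2]. Thus $S$ acts centrally on $\mathsf D$, and on $R$-bimodules through the left factor. On homology, $s$ acts as multiplication by $\chi(s)$.

The spectral sequence of [S1] has at most $d+1$ columns. We use two consequences.

- The image of $\chi$ is central and its kernel is nilpotent [S1, §2].
- If $x\in H$ is central of even degree, then $x^{p^e}\in\chi(S)$ for large $e$.

The second is Quillen's argument, as used in [S1] and [JM]. The class $x$ is central in $E^2$, and on each page the $p$-th power of an even central class is a cycle.

**2.2. Hopf algebras** [MM]. The following facts hold for connected Hopf algebras of finite type over $k$.

- Such an algebra is free over each Hopf subalgebra.
- A surjection $G\to G'$ of cocommutative ones has a Hopf kernel $Z\subset G$, and $G\cong Z\otimes G'$ as $Z$-modules.
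- (Borel) A commutative one is, as an algebra, a tensor product of exterior, polynomial and truncated polynomial algebras on one generator.

**2.3. Every positive-degree class in $H^*(\Omega X;k)=H^\vee$ is nilpotent.** The Eilenberg–Moore filtration of $H^*(\Omega X;k)$ is exhaustive and stable under Steenrod operations [Re, Sm]. Its $s$-th quotient is a subquotient of a shift of $\widetilde H^*(X;k)^{\otimes s}$, so every stage is finite-dimensional. All the powers $x^{p^e}$ lie in the same stage as $x$, so they eventually vanish.

**2.4. Local systems.** For a connected space $Y$, the category $\mathsf D(C_*(\Omega Y))$ is the homotopy category of $\infty$-local systems of chain complexes on $Y$. It has a pointwise tensor product with unit $k$, which is exact and preserves coproducts in each variable. Moreover $H_*(M\otimes N)=H_*M\otimes H_*N$, with the diagonal action of $H_*(\Omega Y)$.

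Inversion of loops identifies $R$-bimodules with local systems on $X\times X$. Let $\delta:X\to X\times X$ be the diagonal. Restriction $\delta^*$ is monoidal and does not change the underlying homology. Its left adjoint $\delta_!$ sends $R$ to the free bimodule $R^e$, and sends $k$ to the diagonal bimodule, which we call $U$. Thus
$$H_*U=H,\qquad S=[U,U]_*,\qquad [U,B]_*=[k,\delta^*B]_*.$$

Since $\operatorname{Tor}^R(k,k)=H_*(X;k)$, the left or right $R$-module $k$ has a semifree resolution with $\ell$ generators, lying in degrees $0,\dots,d$. Hence $k$ is compact, and $U$ is an iterated extension of $\ell$ shifts of $R^e$.

As $R$ is connective and $H_0=k$, objects of $\mathsf D$ have Postnikov truncations. An object with homology in a single degree is a sum of copies of a shift of $k$.

**2.5. Koszul objects.** For a homogeneous element $s$ acting centrally, $M/\!/s$ is the cone of $s:\Sigma^{|s|}M\to M$. Iteration gives a map $M\to M/\!/(s_1,\dots,s_r)$. By the long exact sequences, a power of each $s_i$ annihilates $[N,M/\!/(s_1,\dots,s_r)]_*$ for every $N$.

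**2.6. Stratification** [BIK1, BIK2]. Let a graded-commutative Noetherian ring $T$ act centrally on $\mathsf D$. For a homogeneous prime $\mathfrak q$, let $\Gamma_{\mathfrak q}\mathsf D$ be the subcategory of objects whose homology is $\mathfrak q$-local and $\mathfrak q$-torsion. The ring $T$ *stratifies* $\mathsf D$ if the local-global principle holds and no $\Gamma_{\mathfrak q}\mathsf D$ has a nonzero proper localizing subcategory. The local-global principle is automatic when $T$ has finite Krull dimension.

If $T$ stratifies $\mathsf D$, localizing subcategories correspond to subsets of $\{\mathfrak q:\Gamma_{\mathfrak q}\mathsf D\neq0\}$. Suppose in addition that $H$ is finite over $T$. Then this set is the support of the $T$-module $H$, its specialization-closed subsets classify the thick subcategories of compact objects, and the telescope conjecture holds. See [BIK1, §5] and [BIK2, §1].

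## 3. Central Hopf subalgebras

Call $P\subset H$ *admissible* if it is a central Hopf subalgebra that is a polynomial algebra on finitely many generators of positive even degree. We allow $P=k$. If $P$ is admissible, so is
$$P^{(e)}=\{a^{p^e}:a\in P\},$$
and $P$ is finite over $P^{(e)}$.

The following lemma does not assume that $X$ is elliptic.

**Lemma 3.1.** *Any finite set of homogeneous central elements of $H$ lies in a subalgebra $G\subset H$ that is finite over an admissible subalgebra $P\subset G$.*

*Proof.* Consider the adjoint action $\operatorname{ad}(h)a=\sum\pm h'a\,\sigma(h'')$. Its invariants are the central elements. The product is equivariant for this action, and so is the coproduct, because $H$ is cocommutative.

For a central element $z$, the invariant tensor $\Delta z$ defines an equivariant map $H^\vee\to H$. Its image is a finite-dimensional ad-stable subcoalgebra containing $z$. Let $C$ be the sum of these subcoalgebras over the given elements, and let $G$ be the subalgebra generated by $C$. Then $G$ is a finitely generated ad-stable Hopf subalgebra.

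The matrix coefficients of the $H$-module $C$ span a finite-dimensional subcoalgebra of $H^\vee$. They generate a Hopf subalgebra $B\subset H^\vee$, which is finite-dimensional by 2.3. Define $\rho(a)$ to be the function $h\mapsto\pm\operatorname{ad}(h)a$. The map $\rho$ is multiplicative for the convolution product and sends $C$ into $C\otimes B$. It is therefore an algebra map
$$\rho:G\to G\otimes B,\qquad \rho(a)\in a\otimes1+G\otimes B^+.$$
In particular, the action of $H$ on $G$ factors through the finite-dimensional Hopf quotient $\pi:H\to B^\vee$.

Let $Z$ be the Hopf kernel of $G\to\pi(G)$. By 2.2, $G$ is finite over $Z$. The adjoint action of $Z$ on $G$ is trivial, so the identity
$$ha=\sum\pm(\operatorname{ad}(h')a)\,h''$$
shows that $Z$ is central in $G$. By the Artin–Tate lemma, $Z$ is a finitely generated algebra.

By Borel's theorem, for a large power $q$ of $p$, the $q$-th powers of the homogeneous elements of $Z$ span a polynomial algebra $P'$ on generators of even degree. This is a Hopf subalgebra, because Frobenius commutes with the coproduct. Moreover $Z$, and hence $G$, is finite over $P'$.

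Choose $e$ with $(B^+)^{p^e}=0$. For $a\in P'$, the element $a\otimes1$ is central in $G\otimes B$, so
$$\rho(a^{p^e})=a^{p^e}\otimes1+(\rho(a)-a\otimes1)^{p^e}=a^{p^e}\otimes1.$$
Thus $a^{p^e}$ is central in all of $H$. Take $P=\{a^{p^e}:a\in P'\}$. ∎

## 4. Noetherian Hochschild cohomology forces ellipticity

We will bound the cup length in the dual of a Hopf quotient of $H$. The argument is suggested by the mapping theorem of Félix and Halperin [FH], but needs no commutative model. It uses one vanishing lemma and one extension lemma.

**Lemma 4.1.** *Let $N\in\mathsf D$ satisfy $[k,N]_n=0$ for all $n\ge n_0$. Let $W\in\mathsf D$ have degreewise finite-dimensional homology, concentrated in degrees $\ge n_0+d$. Then every morphism $f:N\to W$ is zero on homology.*

*Proof.* The augmentation $\varepsilon:R\to k$ has fibre $\tau_{\ge1}R$. The resolution of $k$ in 2.4 shows that $[k,\tau_{\ge1}R]_{-d-1}=0$. Hence
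$$\varepsilon_*:[k,R]_{-d}\longrightarrow[k,k]_{-d}=H^d(X;k)\neq0\tag{1}$$
is surjective.

Suppose $H_j(f)\ne0$, and replace $W$ by $\tau_{\le j}W$. Now $W$ is a finite iterated extension of objects $\Sigma^ik$ with $i\ge n_0+d$. It is therefore dualizable, with dual $W^*$ say, and
$$[k,W^*\otimes N]_{-d}=[W,N]_{-d}=0.$$

The adjoint $W^*\otimes N\to k$ of $f$ is nonzero on $H_0$. A class mapping to $1$ gives a factorization of $\varepsilon$ as $R\to W^*\otimes N\to k$. So (1) factors through the zero group, a contradiction. ∎

**Lemma 4.2.** *Let $z_1,\dots,z_c\in S$ have even degree, and put*
$$K'=U/\!/(z_1^{\ell},z_2^{2\ell},\dots,z_c^{2^{c-1}\ell}).$$
*If $B$ is a bimodule with $\chi(z_i)H_*B=0$ for all $i$, then every morphism $U\to B$ factors through $U\to K'$.*

*Proof.* Each $z_i$ annihilates $[R^e,B]_*=H_*B$. By 2.4, each $z_i^\ell$ annihilates $[U,B]_*$.

Let $U_0=U$ and $U_j=U_{j-1}/\!/z_j^{2^{j-1}\ell}$. The module $[U_j,B]_*$ is an extension of a submodule and a quotient of shifts of $[U_{j-1},B]_*$. By induction, every $z_i^{2^j\ell}$ annihilates $[U_j,B]_*$. In particular, any morphism $U_{j-1}\to B$ is killed by $z_j^{2^{j-1}\ell}$, so it extends over $U_j$. ∎

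The point of Lemma 4.2 is that $K'$ does not depend on $B$.

**Theorem 4.3.** *Suppose $S$ is Noetherian. Then $S$ has a polynomial subalgebra that $\chi$ maps isomorphically onto an admissible $P\subset H$, and both $S$ and $H$ are finite over it. In particular $X$ is $p$-elliptic.*

*Proof.* **Step 1: the choice of $P$.** The algebra $\chi(S)$ is connected, Noetherian and central, so it is generated by finitely many central elements. Lemma 3.1 gives an algebra $G\supset\chi(S)$ that is finite over an admissible $P=k[x_1,\dots,x_c]$.

By 2.1, after replacing $P$ by some $P^{(e)}$ we may write $x_i=\chi(z_i)$. Identify $k[z_1,\dots,z_c]\subset S$ with $P$. Since $P\subset\chi(S)\subset G$, the algebra $\chi(S)$ is finite over $P$. The ideal $J=\ker\chi$ is nilpotent, and each $J^i/J^{i+1}$ is finite over $\chi(S)$. Hence $S$ is finite over $P$.

It remains to prove that the Hopf algebra $\overline H=H/P^+H$ is finite-dimensional.

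**Step 2: two Koszul objects.** Put $K=U/\!/(z_1,\dots,z_c)$. As $H$ is free over $P$, we have $H_*K=\overline H$, and $U\to K$ induces the projection.

Let $K'$ be as in Lemma 4.2. The $P$-module $[U,K']_*$ is finite, because $[U,U]_*=S$ is finite. It is annihilated by a power of every $z_i$, so it is finite-dimensional. Choose $n_0$ with
$$[k,\delta^*K']_n=[U,K']_n=0\qquad(n\ge n_0).$$

**Step 3: iterated diagonals.** Let $\iota:k\to\delta^*K$ be adjoint to $U\to K$, and let $W$ be its cone. Then $H_*W=\overline H/k\cdot1$ lies in degrees $\ge1$.

For $m\ge1$, let $\varphi_m:U\to K^{\otimes m}$ be adjoint to $\iota^{\otimes m}$. On homology, $\varphi_m$ is left $H$-linear and sends $1$ to $1^{\otimes m}$. It is therefore the projection $H\to\overline H$ followed by the iterated coproduct $\overline H\to\overline H^{\otimes m}$.

Since $P$ is a Hopf subalgebra acting trivially on $\overline H$, it acts trivially on $\overline H^{\otimes m}$. By Lemma 4.2, $\varphi_m$ factors through $K'$ for every $m$. We obtain a composite
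$$\delta^*U\longrightarrow\delta^*K'\longrightarrow(\delta^*K)^{\otimes m}\longrightarrow W^{\otimes m}.$$
The homology of $W^{\otimes m}$ lies in degrees $\ge m$. For $m\ge n_0+d$, Lemma 4.1 shows that this composite is zero on homology.

**Step 4: conclusion.** For such an $m$, the reduced iterated coproduct $\overline H\to(\overline H/k\cdot1)^{\otimes m}$ vanishes. Dually, every product of $m$ elements of $(\overline H^\vee)^+$ is zero. The Borel decomposition of $\overline H^\vee$ thus has fewer than $m$ factors, and none of them is polynomial. So $\overline H$ is finite-dimensional. Hence $H$ is finite over $P$ and has polynomial growth. ∎

## 5. The F-isomorphism

From here through Theorem 6.3, assume that $S$ is Noetherian and fix $P$ as in Theorem 4.3. In particular $H$ is Noetherian.

Put $H^{(e)}=H/(P^{(e)})^+H$, a finite-dimensional Hopf algebra. Make $H^\vee$ a left $H$-module by $(b\phi)(h)=\pm\phi(hb)$. The map $H\to H^{(e)}$ is bijective in degrees below $p^e$, so
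$$H^\vee=\bigcup_e(H^{(e)})^\vee.$$
For an $H$-module $N$, give $H^\vee\otimes N$ the diagonal action. Define $\mathrm{ev}:H^\vee\otimes N\to N$ by $\mathrm{ev}(\phi\otimes n)=\phi(1)n$.

We need the following form of the classical tensor identity.

**Lemma 5.1.** *For a $\mathbb Z$-graded or $\mathbb Z/2$-graded $H$-module $N$, there is a natural isomorphism of $H$-modules*
$$(H^{(e)})^\vee\otimes N\cong\operatorname{Hom}_{P^{(e)}}(H,N).$$
*For every $H$-module $L$, composition with $\mathrm{ev}$ is a bijection*
$$\operatorname{Hom}_H\big(L,(H^{(e)})^\vee\otimes N\big)\cong\operatorname{Hom}_{P^{(e)}}(L,N).\tag{2}$$

*Proof.* Identify $(H^{(e)})^\vee\otimes N$ with the space of linear maps $g:H\to N$ such that $g(ah)=\varepsilon(a)g(h)$ for $a\in P^{(e)}$. The action becomes $(bg)(h)=\sum\pm b''g(hb')$. For such a $g$, and for a $P^{(e)}$-linear map $f:H\to N$, put
$$\Phi(g)(h)=\sum\pm h''g(h'),\qquad \Psi(f)(h)=\sum\pm\sigma(h'')f(h').$$
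As $P^{(e)}$ is a Hopf subalgebra, $\Phi(g)(ah)=a\Phi(g)(h)$ and $\Psi(f)(ah)=\varepsilon(a)\Psi(f)(h)$. The antipode identity and cocommutativity show that $\Phi$ and $\Psi$ are mutually inverse. Also $\Phi(bg)(h)=\pm\Phi(g)(hb)$, so $\Phi$ is $H$-linear. Finally $\Phi(g)(1)=g(1)$, so (2) is the adjunction between restriction and coinduction. ∎

**Proposition 5.2.** *There is a power $q$ of $p$ such that $s^q\in P$ for every homogeneous $s\in S$.*

*Proof.* Let $r=\dim H^{(0)}$, and let $q_1\ge r$ be a power of $p$. We first show that $z^{q_1}\in P$ for every central $z\in H$ of even degree.

Let $F$ be an algebraic closure of the fraction field of $P$. Then $H_F=H\otimes_PF$ is a finite-dimensional $\mathbb Z/2$-graded $F$-algebra. Let $\lambda$ be an eigenvalue of multiplication by $z$ on $H_F$. Its eigenspace $N$ is a nonzero $\mathbb Z/2$-graded submodule. Lemma 5.1 gives an isomorphism
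$$(H^{(0)})^\vee\otimes_kN\cong\operatorname{Hom}_P(H,N)=\operatorname{Hom}_F(H_F,N).$$
It is $H$-linear, and it is $F$-linear for the action of $F$ through $N$.

A composition series of $(H^{(0)})^\vee$ filters the left side with $r$ quotients, each isomorphic to $N$ up to parity. So $(z-\lambda)^r$ annihilates the left side. The right side is a faithful $H_F$-module. Hence $(z-\lambda)^r=0$ in $H_F$, and $z^{q_1}=\lambda^{q_1}$. Since $1$ belongs to a $P$-basis of $H$, we get
$$z^{q_1}\in H\cap F\cdot1=P.$$

Now let $s\in S$ be homogeneous. The element $s^p$ is zero or has even degree. By the above, $s^{pq_1}-a\in\ker\chi$ for some $a\in P$. Choose a power $q_2$ of $p$ with $(\ker\chi)^{q_2}=0$. Then $s^{pq_1q_2}=a^{q_2}\in P$. ∎

In particular, $\mathfrak q\mapsto\mathfrak q\cap P$ is a homeomorphism $\operatorname{Spec}S\to\operatorname{Spec}P$.

## 6. Stratification

Let $V=\operatorname{Hom}_k(R,k)\in\mathsf D$, with the action induced by right multiplication, so that $H_*V=H^\vee$. We show that tensoring with $V$ does not change the localizing subcategory generated by an object. On objects supported at a single prime, it makes the homology injective.

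This is reminiscent of the use of crystals in [AG]. Objects with injective homology are used as in [BK].

**Lemma 6.1.** *For every $M\in\mathsf D$, we have $\operatorname{Loc}(V\otimes M)=\operatorname{Loc}(M)$.*

*Proof.* Dualizing the finite semifree resolution of the right module $k$ gives $k\in\operatorname{thick}(V)$. Conversely, $V$ is the homotopy colimit of its truncations $\tau_{\ge-n}V$, which have finite-dimensional homology. So $V\in\operatorname{Loc}(k)$. Now apply $-\otimes M$ to both statements. ∎

**Lemma 6.2.** *Let $\mathfrak p\in\operatorname{Spec}P$, and let $N,N'$ be graded $H$-modules that are $\mathfrak p$-local and $\mathfrak p$-torsion.*

1. *$H^\vee\otimes N$ is an injective graded $H$-module.*
2. *If $N\ne0$, then $H^\vee\otimes N'$ is a direct summand of $H^\vee\otimes\widetilde N$, for some direct sum $\widetilde N$ of shifts of $N$.*

*Proof.* (1) We use the graded Baer criterion. Let $L\subset H$ be a graded left ideal, and let $L\to H^\vee\otimes N$ be a homogeneous $H$-linear map. As $L$ is finitely generated, the image lies in some $(H^{(e)})^\vee\otimes N$. By (2), the map corresponds to a $P^{(e)}$-linear map $f:L\to N$. The bijections (2) are compatible as $e$ grows. It therefore suffices to extend $f$ to a $P^{(j)}$-linear map $H\to N$ for some $j\ge e$.

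Put $\mathfrak p_j=\mathfrak p\cap P^{(j)}=\{x^{p^j}:x\in\mathfrak p\}$. Since $L$ is finite over $P^{(e)}$ and $N$ is torsion, $\mathfrak p_e^af(L)=0$ for some $a$. By the Artin–Rees lemma, there is $b\ge a$ with
$$L\cap\mathfrak p_e^bH\subset\mathfrak p_e^aL.$$
Choose $j$ with $p^{j-e}\ge b$, so that $\mathfrak p_j\subset\mathfrak p_e^b$. Then $f$ induces a map of graded $P^{(j)}/\mathfrak p_j$-modules
$$L/(L\cap\mathfrak p_jH)\longrightarrow N_0:=\{n\in N:\mathfrak p_jn=0\}.$$

Because $N$ is $\mathfrak p$-local, $N_0$ is a module over the graded fraction field of the domain $P^{(j)}/\mathfrak p_j$. So $N_0$ is an injective graded module over that domain. The map therefore extends to $H/\mathfrak p_jH$, as required.

(2) Put $I=H^\vee\otimes N'$. Filtering $H^\vee$ by degree expresses $I$ as an increasing union of finite iterated extensions of shifts of $N'$. Hence $I$ is $\mathfrak p$-local and $\mathfrak p$-torsion. It follows that
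$$L=\{y\in I:\mathfrak py=0\}$$
is an essential $H$-submodule of $I$. As a $P$-module, $L$ is a sum of shifts of the graded residue field $\kappa(\mathfrak p)$.

Since $N\ne0$, it contains a shift of $\kappa(\mathfrak p)$. So there is a $P$-linear injection $L\to\widetilde N$ into a sum of shifts of $N$. By (2) it lifts to an $H$-linear map $L\to H^\vee\otimes\widetilde N$, which is necessarily injective.

By part (1) for $\widetilde N$, this map extends to $I$. The extension is injective because $L$ is essential. It splits by part (1) for $N'$. ∎

**Theorem 6.3.** *If $S$ is Noetherian, then it stratifies $\mathsf D$.*

*Proof.* The local-global principle holds because $S$ has finite Krull dimension. Let $M,M'\in\Gamma_{\mathfrak q}\mathsf D$ with $M\ne0$. We must show that $M'\in\operatorname{Loc}(M)$.

If $Y\in\mathsf D$ has injective homology, then
$$[L,Y]_*\longrightarrow\operatorname{Hom}_H(H_*L,H_*Y)\tag{3}$$
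is bijective for all $L$. Indeed, both sides are cohomological in $L$, both send coproducts to products, and they agree at $L=R$.

Apply Lemma 6.2 with $\mathfrak p=\mathfrak q\cap P$, $N=H_*M$ and $N'=H_*M'$. We get a sum $\widetilde M$ of shifts of $M$ such that $H_*(V\otimes M')$ is a retract of $H_*(V\otimes\widetilde M)$, and both modules are injective. By (3), $V\otimes M'$ is a retract of $V\otimes\widetilde M$ in $\mathsf D$. Lemma 6.1 now gives
$$M'\in\operatorname{Loc}(V\otimes M')\subset\operatorname{Loc}(V\otimes M)=\operatorname{Loc}(M).\qquad∎$$

We now drop the assumption that $S$ is Noetherian.

**Proposition 6.4.** *If a graded-commutative Noetherian ring $T$ stratifies $\mathsf D$, then $X$ is $p$-elliptic.*

*Proof.* The ring $T$ acts on the homology of every object through a homomorphism $T\to H$. Let $\mathfrak m$ be the kernel of $T\to H\to k$. Homogeneous elements outside $\mathfrak m$ act as nonzero scalars. Elements of $\mathfrak m$ of degree $\le0$ act as zero.

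Choose finitely many homogeneous generators of $\mathfrak m$, and let $t_1,\dots,t_r$ be those of positive degree. Both $k$ and $R'=R/\!/(t_1,\dots,t_r)$ lie in $\Gamma_{\mathfrak m}\mathsf D$. By stratification, $R'\in\operatorname{Loc}(k)$. Both objects are compact, so $R'\in\operatorname{thick}(k)$ by [N, Lemma 2.2]. Hence $H_*R'$ is finite-dimensional.

For compact $M$ and $|t|>0$, the long exact sequence gives
$$\dim H_nM\le\dim H_{n-|t|}M+\dim H_n(M/\!/t).$$
As $H_*M$ is bounded below, polynomial growth of $H_*(M/\!/t)$ implies polynomial growth of $H_*M$. Applying this $r$ times shows that $H$ has polynomial growth. ∎

**Proof of Theorem A.** The implication (a)⇒(b) is [S1, Corollary 1.2]. Theorem 4.3 and Proposition 5.2 show that (b) implies (a), (c) and the final assertion. Theorem 6.3 is (b)⇒(d). The implications (c)⇒(b) and (d)⇒(e) are immediate. Proposition 6.4 is (e)⇒(a). ∎

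**Proof of Corollary B.** For a closed simply connected manifold, $S$ is the Chas–Sullivan ring [CJ, Ma]. Part (1) therefore follows from the equivalence of (a), (b) and (c).

For (2), $H$ is a finite faithful $P$-module, so its support is all of $\operatorname{Spec}S\cong\operatorname{Spec}P$. Now apply 2.6. ∎

## 7. Commutative algebras: proof of Theorem C

This section is independent of the preceding ones. Now $k$ is an arbitrary field, and Ext is graded cohomologically.

The ring $HH^*(A)$ is Noetherian exactly when it is a finitely generated $A$-algebra. Its formation commutes with localization and with extension of $k$.

The "if" direction is known. Finite generation can be checked on a finite cover by principal open sets, so we may assume that $A$ is a polynomial ring modulo a regular sequence. Then $HH^*(A)$ is the cohomology of a finite dg module over a polynomial $A$-algebra on finitely many degree two Hochschild classes (see [BR]). Hence it is Noetherian.

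For the converse we use the Hochschild cycles that appear in [AI, §2]. The last step follows Pollitz's approach to complete intersections through Koszul complexes [Po].

**Set-up.** The complete intersection property descends along field extensions, so we may assume that $k$ is algebraically closed. Localize at a maximal ideal, and call the resulting local ring $A$. Let $B$ be the localization of $A\otimes_kA$ at the kernel of $A\otimes_kA\to k$.

The ring $\operatorname{Ext}^*_B(A,A)$ is Noetherian. Its even part $Z$ is then a commutative Noetherian ring over which it is finite. The ring $Z$ acts centrally on $\mathsf D(A)$, and the standard isomorphism
$$\operatorname{Ext}^*_B(A,k)\cong\mathcal E:=\operatorname{Ext}^*_A(k,k)$$
is $Z$-linear.

Write $A=Q/I$, where $(Q,\mathfrak n)$ is regular local and essentially of finite type over $k$, and $I\subset\mathfrak n^2$. Choose minimal generators $x_1,\dots,x_n$ of $\mathfrak n$ and $f_1,\dots,f_c$ of $I$. In the corresponding localization of $Q\otimes_kQ$, the diagonal ideal is generated by the elements $x_i\otimes1-1\otimes x_i$. So we can write
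$$f_j\otimes1-1\otimes f_j=\sum_ig_{ij}\,(x_i\otimes1-1\otimes x_i).$$
Reducing the second factor modulo $\mathfrak n$ gives $f_j=\sum_i\bar g_{ij}x_i$, with $\bar g_{ij}\in\mathfrak n$.

Adjoin exterior variables $t_i$ of degree one and divided power variables $u_j$ of degree two:
$$G=B\langle t_1,\dots,t_n,u_1,\dots,u_c\rangle,\qquad \partial t_i=x_i\otimes1-1\otimes x_i,\qquad \partial u_j=\sum_ig_{ij}t_i.$$
Reducing the second factor gives $F'=G\otimes_Ak=A\langle t,u\rangle$. This is the second stage of Tate's acyclic closure $F$ of $k$ over $A$. We use two classical facts from [Av, §6.3].

- The resolution $F$ is minimal (Gulliksen, Schoeller).
- There are $A$-linear chain derivations $\theta_1,\dots,\theta_n$ of $F$, of homological degree $-1$ and compatible with divided powers, such that $\theta_i(t_j)=\delta_{ij}$.

By minimality, $\mathcal E=(F\otimes_Ak)^\vee$, and the $Z$-linear restriction map
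$$\rho:\mathcal E\longrightarrow\operatorname{Ext}^*_A(F',k)=(F'\otimes_Ak)^\vee$$
is surjective.

**Step 1: a finite quotient of $\mathcal E$.** Let $A^*=\operatorname{Hom}_k(A,k)$, an injective $A$-module. The inclusion $k\to A^*$ induces a $Z$-linear map
$$\tau:\mathcal E=\operatorname{Ext}^*_B(A,k)\longrightarrow\operatorname{Ext}^*_B(A,A^*).$$
We claim that its image is finite over $Z$.

Let $C$ be the Koszul complex on $x_1,\dots,x_n$ over $A$, and let $H_sC$ be its top nonzero homology module. This is a $k$-vector space. A nonzero element of it gives a morphism $k\to\Sigma^{-s}C$ in $\mathsf D(A)$ that is injective on homology. Since $A^*$ is injective, $k\to A^*$ factors through this morphism.

Thus $\tau$ factors through $\operatorname{Ext}^*_B(A,\Sigma^{-s}C)$. This module is finite over $Z$, because $C$ is a bounded complex of finite free $A$-modules. The claim follows.

**Step 2: $\operatorname{Ext}^*_A(F',k)$ is finite over $Z$.** The map $\tau$ is dual to
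$$\operatorname{Tor}^B(A,A)\longrightarrow\operatorname{Tor}^B(A,k)=F\otimes_Ak.\tag{4}$$
For $\alpha\in\mathbb N^c$, the element $\omega_\alpha=t_1\cdots t_n\,u^{(\alpha)}$ is a cycle in $G\otimes_BA$. Indeed, there $\partial t_i=0$, and each term of $\partial u^{(\alpha)}$ contains some $t_i$. Lifting $G\to A$ to a free $B$-resolution of $A$ shows that $\omega_\alpha\in F\otimes_Ak$ lies in the image of (4). Hence $\tau(h)=0$ implies $h(\omega_\alpha)=0$ for all $\alpha$.

Each $\theta_i(u_j)$ has degree one, so it is a linear combination of the $t$'s. Therefore $\theta_i$ preserves $F'$, and acts on it as $\partial/\partial t_i$ plus terms that lower the weight $|\alpha|=\sum_j\alpha_j$. For $J\subset\{1,\dots,n\}$, let $\theta_J$ be the ordered product of the $\theta_i$ with $i\in J$. Then
$$\theta_J(\omega_\alpha)=\pm\Big(\prod_{i\notin J}t_i\Big)u^{(\alpha)}+\text{terms of lower weight}.$$
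By induction on weight, these elements span $F'\otimes_Ak$.

Consider the map
$$\mathcal E\longrightarrow\bigoplus_J\operatorname{im}\tau,\qquad h\longmapsto\big(\tau(h\circ\theta_J)\big)_J.$$
It is $Z$-linear, since $Z$ acts through the centre of $\mathcal E$. We have just shown that its kernel lies in $\ker\rho$. So $\operatorname{Ext}^*_A(F',k)$ is a subquotient of a finite $Z$-module.

**Step 3: $F'$ has bounded homology.** Put $N=\operatorname{Hom}_k(C,k)$. Its homology is finite-dimensional, so $N\in\operatorname{thick}(k)$. By Step 2, $\operatorname{Ext}^*_A(F',N)$ is finite over $Z$.

The complex $N$ is also a bounded complex of injectives, so $\operatorname{Ext}^i_A(N,N)=0$ for $i\gg0$. Elements of $Z$ of large degree therefore act as zero on $\operatorname{Ext}^*_A(F',N)$. Consequently
$$H_i(F'\otimes_AC)^\vee=\operatorname{Ext}^i_A(F',N)=0\qquad(i\gg0).$$
The Koszul long exact sequences and Nakayama's lemma give $H_iF'=0$ for $i\gg0$.

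**Step 4: $f_1,\dots,f_c$ is a regular sequence.** Let $E=Q\langle y_1,\dots,y_c\rangle$ be the Koszul complex with $\partial y_j=f_j$. Consider the extension $E\langle t,u\rangle$ with
$$\partial t_i=x_i,\qquad\partial u_j=\sum_i\bar g_{ij}t_i-y_j.$$
This is a semifree resolution of $k$ over $E$. To see this, replace the variables $y_j$ by the $\partial u_j$. The complex becomes the Koszul resolution $Q\langle t\rangle$ of $k$, tensored with complexes $k\langle\partial u_j,u_j\rangle\simeq k$.

Since $A\otimes_EE\langle t,u\rangle=F'$, Step 3 shows that $\operatorname{Tor}^E(A,k)$ is finite-dimensional. So the minimal semifree resolution of $A$ over $E$ has a finite basis.

Let $\mathfrak q\supset I$ be a prime of $Q$, with residue field $\kappa$. Then $\Lambda=E\otimes_Q\kappa$ is the exterior algebra on $y_1,\dots,y_c$, with zero differential. The dg $\Lambda$-module $A\otimes^{\mathbf L}_Q\kappa$ is nonzero, and it has a minimal semifree model with a finite basis in nonnegative degrees.

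Let $b$ be a basis element of largest degree. The element $y_1\cdots y_c\,b$ is a cycle by minimality. It is not a boundary, because it lies in the top degree of the model. Hence
$$c\le c+|b|\le\operatorname{pd}_{Q_{\mathfrak q}}A_{\mathfrak q}\le\operatorname{ht}\mathfrak q.$$
So the ideal $I$, which has $c$ generators, has height $c$. As $Q$ is regular, $f_1,\dots,f_c$ is a regular sequence, and $A$ is a complete intersection. ∎
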